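\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Fq}{\mathbf{F}_q}
\newcommand{\bFq}{\bar{\mathbf{F}}_q}
\newcommand{\bQl}{\bar{\mathbf{Q}}_{\ell}}
\newcommand{\mcB}{\mathcal{B}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\pD}[1]{{}^{\mathrm{p}}\!D^{\leq #1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
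\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{On square-root cancellation in Weyl sums over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15, 11T23, 11T55, 14F20}
\keywords{Weyl sums, function fields, \'etale cohomology, singular
exponential sums, Lefschetz theorems}

\begin{abstract}
A conjecture of Montgomery predicts the true size of Weyl sums, and in
particular square-root cancellation at badly approximable frequencies.
We study the sum of $e(\alpha x^k)$ over the $N=q^n$ polynomials
$x\in\Fq[t]$ of degree $<n$. We prove that, if the characteristic
exceeds $kn$, then for every $\alpha$ this sum differs from its major
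arc approximation by at most $4(k+1)^n\sqrt{qN}$. This establishes the
conjecture for these sums in large characteristic. Over a fixed field,
of characteristic large in terms of $k$ and $\eps$ only, we obtain the
conjectured bound on arcs of height up to $N^{k^2/(3k-2)}$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}

The subject of this paper is the size of an individual Weyl sum. Let
$k\geq 3$, let $\alpha$ be a real number, and let $a/r$ be a reduced
fraction with $|\alpha-a/r|\leq r^{-2}$. Montgomery
\cite[Ch.~3]{montgomery} conjectured that
\begin{equation}\label{eq-conj}
\sum_{x\leq N}e(\alpha x^k)\ll
N^{1+\eps}\Bigl(\frac{1}{r}+\frac{r}{N^k}\Bigr)^{1/k},
\end{equation}
and that the same holds if terms of lower degree are added to the
phase. For $r$ close to $N^{k/2}$, this is square-root cancellation.
The classical methods are far from this: Weyl differencing saves at
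most $N^{2^{1-k}}$ over the trivial bound, and the estimate derived
from Vinogradov's mean value theorem~\cite{bdg,wooley} saves at most
$N^{1/(k(k-1))}$. In terms of the height $H=r+N^k|r\alpha-a|$,
Vaughan~\cite[Th.~4.1]{vaughan} approximates the sum by a product of
local factors with error $O(H^{1/2+\eps})$, which is essentially
sharp~\cite{bd}. This gives the expected bound $N^{1+\eps}H^{-1/k}$
for $H\leq N^{2k/(k+2)}$.

The same question can be asked over $\Fq[t]$, where $x$ runs over the
$N=q^n$ polynomials of degree $<n$. The sum is then a complete
exponential sum attached to a form $F$ of degree $k$ in $n$ variables.
A theorem of Katz~\cite{katz-singular} bounds it by $q^{(n+s)/2}$, up
to a factor exponential in $n$, where $s$ is the dimension of the
critical locus of $F$. This approach was proposed by
Pugin~\cite{pugin} and carried out by Sawin~\cite{sawin}. When the
characteristic is large and the height is close to $N^{k/2}$, Sawin's
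estimate for $s$ gives the bound
\begin{equation}\label{eq-sawin}
N^{\frac12+\frac{k-2}{4k-4}+\eps},
\end{equation}
for instance $N^{5/8+\eps}$ for cubes. To our knowledge this is the
best pointwise bound known, even for $q\to\infty$. It is also the limit
of the method, since the critical locus can really be that large (see
Section~\ref{sec-motivation}). Hase-Liu~\cite{hl-waring} has recently
shown that large critical loci are rare, which suffices for Waring's
problem in $2k+1$ variables but does not improve the bound at a given
frequency. The results of Sawin and Shusterman~\cite{ss} on short sums
of trace functions assume slopes at most $1$ at infinity, and so do not
cover Weyl sums.

Our goal is to show that a large critical locus does not make the sum
large. In characteristic $p>kn$, we prove that the whole critical locus
contributes, beyond square-root size, nothing but the classical major
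arc term. This gives an asymptotic formula with square-root error for
\emph{every} $\alpha$ (Theorem~\ref{th-large}), and the analogue
of~(\ref{eq-conj}) follows (Corollary~\ref{cor-weyl}). When $q$ is
fixed and $n\to\infty$, the same method gives the expected bound for
$H\leq N^{k^2/(3k-2)}$ (Theorem~\ref{th-fixed} and
Corollary~\ref{cor-fixed}). On a logarithmic scale, this is more than
two thirds of the full range $H\leq N^{k/2}$.

\begin{remark}
(1) We do not prove the conjecture in full for fixed $q$: at height
$N^{k/2}$, Theorem~\ref{th-fixed} only recovers~(\ref{eq-sawin}). We
also do not treat phases with terms of lower degree.

(2) The description of frequencies by finite subschemes of $\Pp^1$ is
taken from Hase-Liu~\cite{hl-genus} and Sawin~\cite{sawin}. In
Section~\ref{sec-dimension}, the auxiliary differential and the tangent
space computation by logarithmic derivatives are adapted
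from~\cite[\S4]{sawin}. The use of Artin's vanishing theorem to prove
Lefschetz theorems is classical (see for instance the appendix
to~\cite{katz-act}). The new ingredient is a comparison of the Weyl
sum, near each piece of its critical locus, with a complete sum which
has many symmetries.
\end{remark}

\subsection*{Notation}
Throughout, $k\geq 3$ is an integer, $\Fq$ is a finite field of
characteristic $p>k$, and $\psi$ is a non-trivial additive character of
$\Fq$. The absolute value on $\Fq((1/t))$ is normalized by $|t|=q$. For
$\alpha\in\Fq((1/t))$, we denote by $e(\alpha)$ the value of $\psi$ at
the coefficient of $t^{-1}$ in $\alpha$. We fix $n\geq 1$ and put
$$
d=n-1,\qquad N=q^n.
$$

A \emph{complex} is a bounded constructible complex of $\bQl$-sheaves,
with $\ell\neq p$, and $\mcL_{\psi(F)}$ is the Artin--Schreier sheaf of
a function $F$. Unless otherwise stated, points, dimensions and
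cohomology groups are taken over $\bFq$. For a form $F$ on a vector
space $V$, we write $\Sing(F)\subset V$ for the cone where $dF=0$. The
projectivization of a cone $C$ is denoted $\Pp(C)$.

\section{Statement of the main results}

For $\alpha\in\Fq((1/t))$, the Weyl sum is
$$
S(\alpha)=\sum_{\substack{x\in\Fq[t]\\ \deg x<n}}e(\alpha x^k).
$$

\begin{definition}[Height and major arc term]
An \emph{approximation} of $\alpha$ is a decomposition
$\alpha=a/r+\beta$, with $a,r\in\Fq[t]$ coprime and $r$ monic. Its
\emph{height} and its \emph{major arc term} are
$$
H=|r|\max(1,q^{kd+2}|\beta|),\qquad
M=\frac{1}{|r|}\sum_{x\bmod r}e\Bigl(\frac{ax^k}{r}\Bigr)
\int_{|y|<N}e(\beta y^k)\,dy,
$$
where the Haar measure gives mass $N$ to the ball $|y|<N$.
\end{definition}

Every $\alpha$ has an approximation of height $H\leq N^{k/2}$. Indeed,
let $R=\lfloor kn/2\rfloor$. Dirichlet's theorem gives $a/r$ with
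$|r|\leq q^R$ and $|r\alpha-a|\leq q^{-R-1}$, and we have
$kd+1-R\leq R$. The following result therefore applies to all
frequencies.

\begin{theorem}[Weyl sums in large characteristic]\label{th-large}
Assume that $p>(k-1)(n-1)$. For any $\alpha\in\Fq((1/t))$ and any
approximation of $\alpha$ of height $H\leq N^{k/2}$, we have
$$
|S(\alpha)-M|\leq 4(k+1)^n\sqrt{qN}.
$$
\end{theorem}

Since $q>(k-1)(n-1)$, the right-hand side is $N^{1/2+o(1)}$ as
$n\to\infty$, uniformly in $q$. Our second result requires no relation
between $p$ and $n$.

\begin{theorem}[Weyl sums in fixed characteristic]\label{th-fixed}
Consider an approximation of $\alpha\in\Fq((1/t))$ of height $H$. If
$H\leq N$, then $S(\alpha)=M$. If $H>N$, then
$$
|S(\alpha)-M|\leq 4(k+1)^n\sqrt{qN}\,N^{\frac{3k}{2p}}
\Bigl(\frac{H}{N}\Bigr)^{\frac{1}{2k-2}}.
$$
\end{theorem}

The first assertion is well known, and is included for completeness.

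\section{Arithmetic motivation of the proof}\label{sec-motivation}

This section is heuristic, and is not used later. Take $k=3$ and
$\alpha=a/r^2$, with $r$ squarefree and $|r|<N$. Writing $x=u+rv$ with
$\deg u<\deg r$, we have
$$
e(\alpha x^3)=e\Bigl(\frac{au^3}{r^2}\Bigr)e\Bigl(\frac{3au^2v}{r}\Bigr).
$$
Thus every multiple of $r$ is a critical point of the phase. Stationary
phase in the variable $u$ produces a quadratic Gauss sum, and suggests
that these points contribute roughly
$$
|r|^{1/2}\sum_{|v|<N/|r|}\Bigl(\frac{v}{r}\Bigr).
$$
The trivial estimate $N|r|^{-1/2}$ corresponds to Katz's bound, and for
$|r|^2=N^{3/2}$ it is the quantity $N^{5/8}$ of~(\ref{eq-sawin}).
Square-root cancellation \emph{along} the critical locus would give
$N^{1/2}$ instead.

In general the critical locus has many components, which are defined
only over $\bFq$, and the singularities along them are too degenerate
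for an explicit computation. However, each component comes from a way
of writing $\alpha$ as a rational function, and so it has a complete
sum attached to it. This complete sum is invariant under changes of
local coordinate at the poles. We will use these symmetries to show
that, along the given component, the complete sum and the Weyl sum have
the same singularities. A Lefschetz theorem then identifies their
contributions beyond square-root size. Finally, complete sums are easy
to evaluate, and at most one of them is large enough to matter.

\section{Preliminaries}

\subsection{Facts from \'etale cohomology}

We write $K\in\pD{a}$ if, for all $b$, the support of the $b$-th
cohomology sheaf of the complex $K$ has dimension at most $a-b$. This
condition is preserved by restriction to subvarieties, by extension by
zero, and by extensions.

\begin{proposition}\label{pr-etale}
Let $X$ be a separated variety and let $K\in\pD{a}$ be a complex on $X$.

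\emph{(1)} If $f\colon X\to Y$ is affine, then $Rf_*K\in\pD{a}$. In
particular, if $X$ is affine, then $H^b(X,K)=0$ for $b>a$.

\emph{(2)} Let $\iota$ be the inclusion of a closed subset of $X$ whose
complement $U$ is a union of $c$ affine open sets. Then $H^b(U,K)=0$
for $b\geq a+c$, and $\iota^!K\in\pD{a+c}$.

\emph{(3)} If the support of $K$ has dimension at most $\delta$, then
$H^b(X,K)=0$ for $b>a+\delta$.

\emph{(4)} Let $F$ be a polynomial of degree at most $k$ on $\Aa^n$
over $\Fq$. The eigenvalues of Frobenius on
$H^i_c(\Aa^n,\mcL_{\psi(F)})$ have modulus at most $q^{i/2}$, and the
sum of the dimensions of these spaces is at most $3(k+1)^n$.
\end{proposition}

\begin{proof}
(1) is Artin's theorem~\cite[Th.~4.1.1]{bbd}.

(2) Let $u$ be the inclusion of $U$. By (1) and the \v{C}ech resolution
for the affine cover, we obtain the first assertion, and also
$Ru_*u^*K\in\pD{a+c-1}$. The second assertion follows from the triangle
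$\iota^!K\to\iota^*K\to\iota^*Ru_*u^*K$.

(3) The $b$-th cohomology sheaf of $K$ has no cohomology in degree
greater than $2\min(\delta,a-b)\leq\delta+a-b$.

(4) is due to Deligne~\cite[Th.~3.3.1]{weilii} and
Katz~\cite[Th.~10]{katz-betti}.
\end{proof}

\subsection{The boundary complex of a form}

Let $F$ be a form of degree $k$ on a vector space $V$ of dimension $n$.
Let $j\colon V\to\bar V=V\sqcup\Pp(V)$ be the projective completion.
For a complex $K$ on $\bar V$, we denote by $K_\infty$ its restriction
to $\Pp(V)$, extended by zero to $\bar V$. The \emph{boundary complex}
of $F$ is
$$
\mcB_F=(Rj_*\mcL_{\psi(F)})_\infty.
$$

\begin{lemma}\label{lm-boundary}
The complex $\mcB_F$ lies in $\pD{n}$ and is supported on
$\Pp(\Sing(F))$. For $i\geq n+2$, there is a canonical isomorphism
$$
H^{i-1}(\bar V,\mcB_F)\simeq H^i_c(V,\mcL_{\psi(F)}).
$$
\end{lemma}

\begin{proof}
The first and last assertions follow from
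Proposition~\ref{pr-etale}~(1) and the triangle
$j_!\mcL_{\psi(F)}\to Rj_*\mcL_{\psi(F)}\to\mcB_F$.

Let $x\notin\Sing(F)$. In a standard chart around $[x]\in\Pp(V)$, we
have $F=w/s^k$, where $s=0$ is the hyperplane at infinity and $w$ is a
dehomogenization of $F$. If $F(x)\neq0$, an \'etale change of the
coordinate $s$ gives $F=s^{-k}$. The stalk of $\mcB_F$ then vanishes,
because $\mcL_{\psi(s^{-k})}$ is totally wild at $s=0$.

If $F(x)=0$, then $(w,s)$ is a smooth map to $\Aa^2$ near $[x]$, by
Euler's relation. By smooth base change, it is enough to show that the
complex $K=Rj_*\mcL_{\psi(w/s^k)}$ on $\Aa^2$ has stalk $K_0=0$ at the
origin. The automorphism $(c,w,s)\mapsto(c,w+cs^k,s)$ of $\Aa^3$ is the
identity on $s=0$, and it transforms the pullback of $K$ into its twist
by $\mcL_{\psi(c)}$. Hence the constant complex $K_0$ on $\Aa^1$ is
isomorphic to $K_0\otimes\mcL_{\psi(c)}$, which forces $K_0=0$.
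\end{proof}

\subsection{A Lefschetz theorem for forms with symmetries}

Assume now that $V$ is a subspace of codimension $c$ of a vector space
$W$, and that $F$ is the restriction of a form $G$ of degree $k$
on $W$.

\begin{definition}[Transversal points]
A \emph{family of symmetries} of $G$ is a smooth variety $\Gamma$ with
a point $1$, together with a morphism $\rho\colon\Gamma\to\GL(W)$ such
that $\rho(1)$ is the identity and $G\circ\rho(g)=G$ for all $g$. A
non-zero vector $x\in V$ is \emph{transversal} if, for some such
family, the map
\begin{equation}\label{eq-action}
\Gamma\times V\lra W,\qquad (g,y)\longmapsto\rho(g)y
\end{equation}
is smooth at $(1,x)$.
\end{definition}

\begin{proposition}[Comparison of boundary complexes]\label{pr-lefschetz}
There is a distinguished triangle
$$
\mcD\lra\mcB_F\stackrel{\theta}{\lra}\mcC
$$
of complexes on $\bar V$ with the following properties.

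\emph{(1)} We have $\mcD\in\pD{n}$, and $\mcC$ is supported on
$\Pp(V\cap\Sing(G))$.

\emph{(2)} For $i\geq n+2$, we have
$H^{i-1}(\bar V,\mcC)\simeq H_c^{i+2c}(W,\mcL_{\psi(G)})(c)$.

\emph{(3)} If $x$ is transversal, then the stalk of $\mcD$ at $[x]$ is
zero, and $\Sing(F)$ coincides with $V\cap\Sing(G)$ in a neighborhood
of $x$.

If $V$, $W$ and $G$ are defined over $\Fq$, then so is the triangle,
and the isomorphisms in \emph{(2)} commute with Frobenius.
\end{proposition}

\begin{proof}
Let $\iota\colon\bar V\to\bar W$ and $j'\colon W\to\bar W$ be the
inclusions, and put $K=j'_!\mcL_{\psi(G)}$. We apply the functor
$\iota^!(c)[2c]$ to the triangle $K\to Rj'_*\mcL_{\psi(G)}\to\mcB_G$.
By base change for $\iota^!$ and purity for the smooth pair $(W,V)$,
the middle term becomes $Rj_*\mcL_{\psi(F)}$. After restriction to
infinity we obtain the required triangle, with
$$
\mcD=(\iota^!K)_\infty(c)[2c],\qquad \mcC=\iota^!\mcB_G(c)[2c].
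$$

(1) The complement $U$ of $\bar V$ in $\bar W$ is a union of $c$ affine
open sets, and $K\in\pD{n+c}$. Hence $\iota^!K\in\pD{n+2c}$ by
Proposition~\ref{pr-etale}~(2), and so $\mcD\in\pD{n}$. The support of
$\mcC$ is given by Lemma~\ref{lm-boundary} applied to $G$.

(2) Since $\mcB_G\in\pD{n+c}$, we have $H^b(U,\mcB_G)=0$ for
$b\geq n+2c$. The natural map
$H^b(\bar V,\iota^!\mcB_G)\to H^b(\bar W,\mcB_G)$ is therefore an
isomorphism for $b\geq n+2c+1$. We take $b=i-1+2c$ and apply
Lemma~\ref{lm-boundary} to $G$. All the maps used so far are canonical,
which gives the last assertion of the proposition.

(3) Let $\sigma(g,y)=(g,\rho(g)y)$, an automorphism of
$\Gamma\times\bar W$. Let $\mathrm{pr}$ denote the projections which
forget $\Gamma$. Since $\sigma$ preserves the open set $\Gamma\times W$
and the function $G$ on it, we have
$\sigma^!\mathrm{pr}^!K\simeq\mathrm{pr}^!K$. Consequently, the map
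$$
\tau=\mathrm{pr}\circ\sigma\circ(1\times\iota)\colon
\Gamma\times\bar V\lra\bar W
$$
satisfies $\tau^!K\simeq\mathrm{pr}^!\iota^!K$. Now $\tau$ is smooth at
$(1,[x])$, because~(\ref{eq-action}) is smooth at $(1,x)$. Up to shifts
and twists, the stalks of the two sides at this point are thus
$K_{[x]}=0$ and $(\iota^!K)_{[x]}$. Hence $\mcD_{[x]}=0$.

Finally, the pullback of $G$ by~(\ref{eq-action}) is the function
$(g,y)\mapsto F(y)$. For $y$ near $x$, this map is smooth at $(1,y)$,
so that $dF(y)=0$ if and only if $dG(y)=0$.
\end{proof}

\subsection{Representations and complete sums}

From now on, $E=\mcO(d\cdot\infty)$ on $\Pp^1$, and $V=H^0(\Pp^1,E)$ is
the space of polynomials of degree $<n$. We identify $\alpha$ with the
linear form on $H^0(\Pp^1,E^k)$ which maps $Y$ to the coefficient of
$t^{-1}$ in $\alpha Y$. With $F(x)=\alpha(x^k)$, we have
$$
S(\alpha)=\sum_{x\in V(\Fq)}\psi(F(x)).
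$$

\begin{definition}[Representations]
A \emph{representation} of $\alpha$ is a pair $\omega=(Z,\lambda)$,
where $Z=\sum m_z z$ is an effective divisor on $\Pp^1$ over $\bFq$,
and $\lambda$ is a linear form on $H^0(Z,E^k)$ which induces $\alpha$
on $H^0(\Pp^1,E^k)$ and does not factor through a smaller divisor. We
put
$$
h(\omega)=\deg Z,\qquad A_\omega=H^0(Z,E),\qquad
L_\omega=\{x\in V : (k-1)\ord_z(x)\geq m_z\text{ for all }z\},
$$
and we denote by $F_\omega$ the form $y\mapsto\lambda(y^k)$ on
$A_\omega$.
\end{definition}

At each point $z$ of $Z$, we fix a uniformizer $\pi$ of the completed
local ring $\mcO_z$ and a trivialization of $E$. Then
$A_\omega=\prod_z\mcO_z/\pi^{m_z}$, and
$$
\lambda(Y)=\sum_{z\in Z}\res_z(Y\omega_z)
$$
for some formal differentials $\omega_z=w_z\,d\pi$, which we also fix.
Each $\omega_z$ has a pole of order exactly $m_z$. It follows that
$\Sing(F_\omega)$ is the set of $y$ with $y^{k-1}=0$, and that
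$L_\omega$ is its inverse image in $V$.

An approximation $\alpha=a/r+\beta$ gives a representation defined over
$\Fq$. Its divisor is the divisor of zeros of $r$ plus
$m_\infty\cdot\infty$, where $q^{m_\infty}=\max(1,q^{kd+2}|\beta|)$.
The two components of $\lambda$ are the coefficients of $t^{-1}$ in
$aY/r$ and in $\beta Y$. For this representation, the definitions give
\begin{equation}\label{eq-main-term}
H=q^{h(\omega)},\qquad
M=\frac{N}{H}\sum_{y\in A_\omega(\Fq)}\psi(F_\omega(y)).
\end{equation}

\begin{lemma}[The critical locus]\label{lm-critical}
\emph{(1)} Distinct representations $\omega$ and $\omega'$ of $\alpha$
satisfy $h(\omega)+h(\omega')\geq kd+2$.

\emph{(2)} The set $\Pp(\Sing(F))$ is the disjoint union of the
$\Pp(L_\omega)$, where $\omega$ runs over all representations of
$\alpha$.
\end{lemma}

\begin{proof}
If $D$ is an effective divisor of degree at most $kd+1$, the map
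$H^0(\Pp^1,E^k)\to H^0(D,E^k)$ is surjective. Hence at most one
representation has $Z\leq D$. Taking $D=Z+Z'$ gives (1).

A vector $x\neq0$ lies in $\Sing(F)$ if and only if $\alpha$ vanishes
on $x^{k-1}V$. This space is the kernel of the restriction to
$D=(k-1)\dv(x)$, a divisor of degree $(k-1)d$. The condition is
therefore equivalent to the existence of a representation, necessarily
unique, with $Z\leq D$. This is (2).
\end{proof}

\begin{lemma}[Complete sums]\label{lm-complete}
For any representation $\omega$, there is an integer
$\kappa(\omega)\geq 2h(\omega)/k$ such that
$H^*_c(A_\omega,\mcL_{\psi(F_\omega)})$ is concentrated in degree
$2h(\omega)-\kappa(\omega)$ and has dimension at most
$(k-1)^{\kappa(\omega)}$.
\end{lemma}

\begin{proof}
By the K\"unneth formula, it suffices to treat the function
$\res(y^k\omega_z)$ on $\mcO_z/\pi^m$, where $\omega_z$ has a pole of
order $m$. We define $\kappa=\kappa(m)$ by induction on $m$. For $m=0$
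we take $\kappa=0$. For $m=1$, the function is a non-zero multiple of
$y^k$ on $\Aa^1$. The cohomology has dimension $k-1$ and lies in
degree $1$, so we take $\kappa=1$.

Let $m\geq2$, and write $y=\sum y_i\pi^i$. The function has degree one
in $y_{m-1}$, and the coefficient of $y_{m-1}$ is a non-zero multiple
of $y_0^{k-1}$. Hence the open set $y_0\neq0$ contributes nothing. On
its complement we write $y=\pi u$ with $u\in\mcO_z/\pi^{m-1}$. The
function becomes $\res(u^k\pi^k\omega_z)$, which is pulled back from
$\mcO_z/\pi^{m'}$ with $m'=\max(m-k,0)$. The dimension of the
cohomology is the same as for $m'$, and we may take
$\kappa(m)=\kappa(m')+2\geq 2m/k$.
\end{proof}

Combining this lemma with~(\ref{eq-main-term}),
Proposition~\ref{pr-etale}~(4) and the trivial bound, we obtain
\begin{equation}\label{eq-bound-m}
|M|\leq N\min\Bigl(1,\frac{k-1}{\sqrt q}\Bigr)^{\kappa(\omega)}.
\end{equation}
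In particular, since $\kappa(\omega)\geq 2h(\omega)/k$, we have
\begin{equation}\label{eq-bound-m2}
|M|\leq(k-1)^nNH^{-1/k}\qquad\text{if }H\leq N^{k/2}.
\end{equation}

\section{Applications and examples}

We first deduce the analogue of~(\ref{eq-conj}) from
Theorem~\ref{th-large}.

\begin{corollary}[The optimal Weyl inequality]\label{cor-weyl}
Let $\eps>0$. Assume that $n$ is large enough in terms of $k$ and
$\eps$, and that $p>(k-1)(n-1)$. If $a$ and $r$ are coprime and
$|\alpha-a/r|\leq|r|^{-2}$, then
$$
|S(\alpha)|\leq N^{1+\eps}
\Bigl(\frac{1}{|r|}+\frac{|r|}{N^k}\Bigr)^{1/k}.
$$
\end{corollary}

\begin{proof}
Let $\Theta=|r|^{-1}+|r|N^{-k}$, so that $\Theta\geq N^{-k/2}$. Choose
an approximation of $\alpha$ of height $H\leq N^{k/2}$, with fraction
$a'/r'$. If $a'/r'=a/r$, then $H\geq|r|$. Otherwise
$$
1\leq|r'(r\alpha-a)-r(r'\alpha-a')|
\leq H\max(|r|^{-1},|r|q^{-kd-2}).
$$
In both cases $H^{-1}\leq q^k\Theta$. Theorem~\ref{th-large}
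and~(\ref{eq-bound-m2}) give
$|S(\alpha)|\leq5q(k+1)^nN\Theta^{1/k}$. Since $q>(k-1)(n-1)$, we have
$5q(k+1)^n\leq N^\eps$ for $n$ large.
\end{proof}

In the same way, Theorem~\ref{th-fixed} and~(\ref{eq-bound-m2}) give
the following.

\begin{corollary}[Weyl's inequality over a fixed field]\label{cor-fixed}
Let $\eps>0$. Assume that $p$ and $n$ are both large enough in terms of
$k$ and $\eps$. If $\alpha$ has an approximation of height
$H\leq N^{k/2}$, then
$$
|S(\alpha)|\leq N^{\eps}\Bigl(NH^{-1/k}
+N^{1/2}(H/N)^{1/(2k-2)}\Bigr).
$$
The first term dominates when $H\leq N^{k^2/(3k-2)}$.
\end{corollary}

For comparison, if $\alpha=a/r^{k-1}$, then $\Sing(F)$ contains all
multiples of $r$ in $V$. Katz's bound is then no better than
$NH^{-1/(2k-2)}$, which exceeds both terms in the parentheses whenever
$1<H<N^{k/2}$.

\begin{example}
(1) If $\alpha=1/r^k$ with $r$ squarefree, then $H=|r|^k$ and
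$M=N/|r|=NH^{-1/k}$. By Theorem~\ref{th-large}, the bound of
Corollary~\ref{cor-weyl} is attained, up to $N^\eps$, at heights as
large as $N^{k/2-o(1)}$.

(2) The factor $\sqrt q$ cannot be removed from
Theorem~\ref{th-large}. Take $k=4$, $n=2$ and $\alpha=t^{-3}$, so that
$H=q^3$ and $M=q$. Then $F(x_0+x_1t)=6x_0^2x_1^2$, and $S(\alpha)-M$ is
$q-1$ times a quadratic Gauss sum. Its modulus is $(1-1/q)\sqrt{qN}$.
\end{example}

\section{Setting up the proof}

Given a representation $\omega$, we apply
Proposition~\ref{pr-lefschetz} to
$$
W=V\oplus A_\omega,\qquad G(x,y)=F_\omega(y),
$$
where $V$ is embedded in $W$ by $x\mapsto(x,x|_Z)$. We have $G|_V=F$,
$c=h(\omega)$ and $V\cap\Sing(G)=L_\omega$. We denote the resulting
triangle by
$$
\mcD_\omega\lra\mcB_F\stackrel{\theta_\omega}{\lra}\mcC_\omega,
$$
and we speak of \emph{$\omega$-transversal} vectors. By
Lemma~\ref{lm-complete}, the space
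$$
T^i_\omega=H_c^{i+2h(\omega)}(W,\mcL_{\psi(G)})(h(\omega))
$$
vanishes unless $i=2n-\kappa(\omega)$. By
Proposition~\ref{pr-lefschetz}~(2), it is isomorphic to
$H^{i-1}(\bar V,\mcC_\omega)$ when $i\geq n+2$.

Both theorems will follow from the next statement.

\begin{proposition}\label{pr-steps}
Let $\omega$ be a representation of $\alpha$, and let $h=h(\omega)$.
\begin{enumerate}
\item If $p>(k-1)d$, then every non-zero vector of $L_\omega$ is
$\omega$-transversal.
\item Assume that $h>n$. Let $\Sigma$ be the cone of non-zero vectors
of $\Sing(F)$ which are not $\omega$-transversal. Then the closure of
$\Pp(\Sigma)$ has dimension at most
$$
\delta=\frac{h-n}{k-1}+\frac{3kn}{p}.
$$
\end{enumerate}
\end{proposition}

We assume this for now and prove the theorems. Let $\omega$ be the
representation attached to the given approximation of $\alpha$.

\medskip
\textbf{Step 1.} Let $b\geq n+1$ be a real number, and suppose that
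$\theta_\omega$ induces an isomorphism on $H^{i-1}$ for all integers
$i>b$. We claim that
\begin{equation}\label{eq-goal}
|S(\alpha)-M|\leq4(k+1)^nq^{b/2}.
\end{equation}
Indeed, by Lemma~\ref{lm-boundary}, there are then
Frobenius-equivariant isomorphisms
$H^i_c(V,\mcL_{\psi(F)})\simeq T^i_\omega$ for $i>b$. We apply the
trace formula to $S(\alpha)$. By Proposition~\ref{pr-etale}~(4), the
degrees $i\leq b$ contribute at most $3(k+1)^nq^{b/2}$.

By~(\ref{eq-main-term}), the alternating sum of the traces of Frobenius
on the spaces $T^i_\omega$ is $M$. So if $2n-\kappa(\omega)>b$, the
degrees $i>b$ contribute exactly $M$. Otherwise they contribute
nothing. In that case $\kappa(\omega)\geq\max(0,2n-b)$,
and~(\ref{eq-bound-m}) gives $|M|\leq(k-1)^nq^{b/2}$. This
proves~(\ref{eq-goal}) in both cases.

\medskip
\textbf{Step 2.} We prove Theorem~\ref{th-large}. Let $\omega'$ run
over all representations of $\alpha$. By Lemma~\ref{lm-critical}~(2),
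the sets $\Pp(L_{\omega'})$ form a partition of $\Pp(\Sing(F))$. By
Propositions~\ref{pr-steps}~(1) and~\ref{pr-lefschetz}~(3), each of
them is open in $\Pp(\Sing(F))$, so only finitely many are non-empty.
Moreover, $\mcC_{\omega'}$ is supported on $\Pp(L_{\omega'})$, and
$\theta_{\omega'}$ is an isomorphism at every point of this set. Since
$\mcB_F$ is supported on $\Pp(\Sing(F))$, a check on stalks shows that
$$
(\theta_{\omega'})_{\omega'}\colon\mcB_F\lra
\bigoplus_{\omega'}\mcC_{\omega'}
$$
is an isomorphism.

Let $i\geq n+2$, and suppose that
$H^{i-1}(\bar V,\mcC_{\omega'})\neq0$. Then
$\kappa(\omega')=2n-i\leq n-2$, hence $h(\omega')\leq k(n-2)/2$. Since
$h(\omega)\leq kn/2$ by assumption, we get
$h(\omega)+h(\omega')\leq kd$. Lemma~\ref{lm-critical}~(1) now forces
$\omega'=\omega$. Thus $\theta_\omega$ is an isomorphism on $H^{i-1}$
for all $i\geq n+2$, and~(\ref{eq-goal}) with $b=n+1$ is the theorem.

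\medskip
\textbf{Step 3.} We prove Theorem~\ref{th-fixed}. If $h(\omega)\leq n$,
the restriction $V\to A_\omega$ is surjective, and $S(\alpha)=M$
by~(\ref{eq-main-term}). Assume that $h(\omega)>n$. Both $\mcB_F$ and
$\mcC_\omega$ vanish outside $\Pp(\Sing(F))$, so $\mcD_\omega$ is
supported on $\Pp(\Sigma)$ by Proposition~\ref{pr-lefschetz}~(3). Since
$\mcD_\omega\in\pD{n}$, Propositions~\ref{pr-steps}~(2)
and~\ref{pr-etale}~(3) show that it has no cohomology in degree
$>n+\delta$. Hence~(\ref{eq-goal}) holds with $b=n+1+\delta$, which is
the stated bound.

\begin{remark}
Step 2 proves a purely geometric statement. If $p>(k-1)(n-1)$, then
$H^*_c(V,\mcL_{\psi(F)})$ is concentrated in degrees $n$, $n+1$ and at
most one further degree, whatever the dimension of $\Sing(F)$. (The
groups of degree $<n$ vanish because $V$ is smooth and affine.)
\end{remark}

\section{Proposition~\ref{pr-steps}: proof of (1)}

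\subsection{The symmetries of a complete sum}

This subsection uses only $p>k$. Fix $z\in Z$, and write $m=m_z$ and
$w=w_z$. A prime denotes the derivative with respect to $\pi$. To a
point $(c_0,\ldots,c_{m-1})$ of $\Gamma_z=\Gm\times\Aa^{m-1}$ we attach
the change of coordinate
$$
\varphi=c_0^k\,\pi\,(1+c_1\pi+\cdots+c_{m-1}\pi^{m-1}).
$$
The ratio $\varphi^*\omega_z/\omega_z$ belongs to
$c_0^{k(1-m)}(1+\pi\mcO_z)$. It has a unique $k$-th root $u$ in
$c_0^{1-m}(1+\pi\mcO_z)$, and the coefficients of $u$ are regular
functions on $\Gamma_z$. The map
$$
y\longmapsto u\cdot(y\circ\varphi)
$$
is a linear automorphism of $\mcO_z/\pi^m$. It replaces $y^k\omega_z$
by $\varphi^*(y^k\omega_z)$, and so it preserves $\res_z(y^k\omega_z)$.

Differentiating at $\varphi=\pi$, we obtain the operators
\begin{equation}\label{eq-delta}
D_\xi y=\xi y'+\frac{(\xi w)'}{kw}\,y,\qquad\xi\in\pi\mcO_z.
\end{equation}
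Those with $\xi\in\pi^{m+1}\mcO_z$ act by zero on $\mcO_z/\pi^m$. We
record the identity
\begin{equation}\label{eq-exact}
kwy^{k-1}D_\xi y=(\xi wy^k)'.
\end{equation}

The variety $\Gamma=\GL(V)\times\prod_z\Gamma_z$ is a family of
symmetries of $G$ on $V\oplus A_\omega$. For $x\neq0$, the image of the
differential of~(\ref{eq-action}) at $(1,x)$ contains $V\oplus0$,
thanks to the factor $\GL(V)$. Hence $x$ is $\omega$-transversal as
soon as
\begin{equation}\label{eq-criterion}
V|_Z+\bigoplus_{z\in Z}\{D_\xi x:\xi\in\pi\mcO_z\}=A_\omega.
\end{equation}

\subsection{Transversality in large characteristic}

Let $x\in L_\omega$ be non-zero, and let $v_z=\ord_z(x)$.
By~(\ref{eq-delta}), for $\xi=\pi^{j+1}$ with $j\geq0$, we have
$$
D_\xi x\equiv\frac{kv_z+j+1-m_z}{k}\,\pi^jx\pmod{\pi^{v_z+j+1}}.
$$
Suppose that $0\leq j<m_z-v_z$. Since $m_z\leq(k-1)v_z$, we have
$$
0<kv_z+j+1-m_z\leq(k-1)v_z\leq(k-1)d<p.
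$$
Thus $D_\xi x$ has order exactly $v_z+j$, and these elements span the
image of $\pi^{v_z}\mcO_z$ in $\mcO_z/\pi^{m_z}$. On the other hand,
$V$ surjects onto $\prod_z\mcO_z/\pi^{v_z}$, because $\sum v_z\leq d$.
This proves~(\ref{eq-criterion}), and with it part (1) of the
proposition.

\section{Proposition~\ref{pr-steps}: proof of (2)}\label{sec-dimension}

By Serre duality, a linear form on $A_\omega$ which vanishes on $V|_Z$
is given by $y\mapsto\sum_z\res_z(y\eta)$, for a global section $\eta$
of $\Omega^1\otimes E^{-1}(Z)$. This line bundle has degree $h-n-1$.
When computing orders, we view $\eta$ as a rational section of
$\Omega^1\otimes E^{-1}$, so that $\ord_z(\eta)\geq-m_z$.

For non-zero $x\in V$ and non-zero $\eta$, the product $x\eta$ is a
rational differential whose poles lie in $Z$. For $z\in Z$, we put
$$
\nu_z=\max(0,-\ord_z(x\eta)),\qquad
\phi_z=\frac{x^{k-1}\omega_z}{\eta}=\pi^{\mu_z}u_z
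\quad\text{with }u_z\in\mcO_z^\times,
$$
and we define
$$
\Phi(x,\eta)=(u_z\bmod\pi^{\nu_z})_z\in
\prod_{\nu_z>0}(\mcO_z/\pi^{\nu_z})^\times.
$$
The \emph{type} of $(x,\eta)$ consists of the orders of $x$ and $\eta$
at each point of $Z$, together with the list of their orders
$(i_s,j_s)$ at the distinct zeros $y_1,\ldots,y_R$ of $x\eta$ outside
$Z$. There are finitely many types, and the type determines the
integers $\nu_z$ and $\mu_z$. We will bound first the image, and then
the fibers, of the map $\Phi$.

\begin{lemma}\label{lm-image}
For each $x\in\Sigma$ there exists $\eta\neq0$ such that $\Phi(x,\eta)$
belongs to a closed set which depends only on the type of $(x,\eta)$
and has dimension at most $(2k-3)d/p$.
\end{lemma}

\begin{proof}
Assume first that $x\notin L_\omega$. The linear form
$y\mapsto\lambda(x^{k-1}y)$ on $A_\omega$ is then non-zero, and it
vanishes on $V|_Z$ because $x\in\Sing(F)$. For the corresponding
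$\eta$, the difference $x^{k-1}\omega_z-\eta$ is regular at each
$z\in Z$. If $\nu_z>0$, then $\ord_z(\eta)\leq-\nu_z$, and so
$\phi_z\equiv1\pmod{\pi^{\nu_z}}$. Thus $\Phi(x,\eta)=1$.

Assume now that $x\in L_\omega$. Since~(\ref{eq-criterion}) fails,
there is $\eta\neq0$ with $\res_z(\eta D_\xi x)=0$ for all $z\in Z$ and
all $\xi\in\pi\mcO_z$. By~(\ref{eq-exact}) and integration by parts, we
get
$$
0=\res_z\bigl(\phi_z^{-1}\,d(\xi w_zx^k)\bigr)
=\res_z\Bigl(\xi\,\frac{\phi_z'}{\phi_z}\,x\eta\Bigr).
$$
Let $z$ be a point with $\nu_z>0$. Since $\xi\in\pi\mcO_z$ is
arbitrary, it follows that
$$
\frac{\phi_z'}{\phi_z}=\frac{\mu_z}{\pi}+\frac{u_z'}{u_z}
\in\pi^{\nu_z-1}\mcO_z.
$$
Hence $p$ divides $\mu_z$, and $u_z$ is congruent modulo $\pi^{\nu_z}$
to a polynomial in $\pi^p$. Such classes form a closed set of dimension
$\lceil\nu_z/p\rceil$, which contains $1$.

Let $v_z=\ord_z(x)$. We have $\mu_z=(k-1)v_z-m_z-\ord_z(\eta)$, with
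$m_z\leq(k-1)v_z$ and $-m_z\leq\ord_z(\eta)<0$. Therefore
$0<\mu_z\leq(k-1)v_z$, and so $p\leq(k-1)v_z$. Since also
$\nu_z\leq m_z-v_z\leq(k-2)v_z$, we obtain
$$
\Bigl\lceil\frac{\nu_z}{p}\Bigr\rceil\leq\frac{(k-2)v_z}{p}+1
\leq\frac{(2k-3)v_z}{p}.
$$
We conclude by summing over $z$, using $\sum v_z\leq d$.
\end{proof}

\begin{lemma}\label{lm-fibers}
On the set of pairs $(x,\eta)$ of a given type, the fibers of $\Phi$
have dimension at most
$$
1+\frac{h-n-1}{k-1}+\frac{(k-1)d}{p}.
$$
\end{lemma}

\begin{proof}
Choose a coordinate $T$ on $\Pp^1$ whose pole is a point of $Z$. The
pairs of the given type are
$$
x=\gamma_1x_*\prod_{s=1}^R(T-y_s)^{i_s},\qquad
\eta=\gamma_2\eta_*\prod_{s=1}^R(T-y_s)^{j_s},
$$
where $x_*$ and $\eta_*$ are fixed rational sections with divisors
supported on $Z$. The parameters are the non-zero scalars
$\gamma_1,\gamma_2$ and the distinct points $y_s\notin Z$. Put
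$n_s=(k-1)i_s-j_s$. Along a tangent vector
$(\dot\gamma_1,\dot\gamma_2,(\dot y_s))$, the logarithmic derivative of
$u_z$ is the expansion at $z$ of the rational function
$$
f=(k-1)\frac{\dot\gamma_1}{\gamma_1}-\frac{\dot\gamma_2}{\gamma_2}
-\sum_{s=1}^R\frac{n_s\dot y_s}{T-y_s},
$$
which does not depend on $z$.

If the vector is tangent to a fiber of $\Phi$, then $f$ vanishes to
order at least $\nu_z$ at each $z\in Z$. Now $\sum\nu_z$ is the number
of poles of the differential $x\eta$, which exceeds its number of zeros
by $2$. Thus $\sum\nu_z\geq R+2$. Since $f$ has at most $R$ poles, we
must have $f=0$. This determines $\dot\gamma_2$ in terms of
$\dot\gamma_1$, and forces $\dot y_s=0$ unless $p\mid n_s$. The tangent
spaces of the fibers therefore have dimension at most
$1+|\{s:p\mid n_s\}|$.

Since $\sum j_s\leq h-n-1$, at most $(h-n-1)/(k-1)$ indices satisfy
$j_s\geq k-1$. For any other index we have $n_s>-p$, and $n_s\neq0$
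because $(i_s,j_s)\neq(0,0)$. For such an index, $p\mid n_s$ implies
$(k-1)i_s\geq p$. Since $\sum i_s\leq d$, this happens at most
$(k-1)d/p$ times.
\end{proof}

By the two lemmas, $\Sigma$ is contained in a finite union of
constructible sets of dimension at most
$$
1+\frac{h-n-1}{k-1}+\frac{(3k-4)d}{p}\leq1+\delta.
$$
As $\Sigma$ is a cone, the closure of $\Pp(\Sigma)$ has dimension at
most $\delta$. This completes the proof of
Proposition~\ref{pr-steps}, and hence of Theorems~\ref{th-large}
and~\ref{th-fixed}.

\end{document}
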